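# Spectral gaps on loop spaces: existence over compact manifolds and semiclassical asymptotics

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the Ornstein–Uhlenbeck operator on the pinned path space over a compact simply connected manifold has a spectral gap if every geodesic issuing from one end point has a conjugate point. If the Ricci curvature is positive, a logarithmic Sobolev inequality holds. In particular both hold over spheres. We determine the semiclassical limit of the gap, for arbitrary end points, over a class of manifolds which includes compact positively curved ones, simply connected ones of pinched negative curvature, and the rotationally symmetric ones treated by Aida. We also show that the logarithmic Sobolev inequality fails over hyperbolic spaces.

## 1. Introduction

A probability measure $Z_\lambda^{-1}e^{-\lambda E}dx$ on a finite dimensional manifold carries the Dirichlet form $\int|\nabla F|^2$. Suppose that $E$ behaves well at infinity and that its only critical point is a non-degenerate minimum. Then the spectral gap $e_2^\lambda$ of this form is asymptotic to $\sigma_1\lambda$, where $\sigma_1$ is the least eigenvalue of the Hessian at the minimum.

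The Brownian bridge measure with variance $1/\lambda$ on the space $P_{x,y}(M)$ of paths from $x$ to $y$ in a Riemannian manifold is formally of this type. Here $E$ is the energy, and the critical points are the geodesics. We ask whether the corresponding form has a gap, and how the gap behaves as $\lambda\to\infty$.

On the unpinned path space the gap was established by Fang [F]. For pinned paths, Gross [Gr] and Gong and Ma [GM], among others, proved logarithmic Sobolev inequalities with a potential term, and Aida [A2] proved one with an unbounded coefficient. Eberle [E1] constructed a compact simply connected manifold for which there is no gap, and he studied local gaps in [E2]. Chen, Li and Wu obtained the gap over hyperbolic spaces [CLW1] and a weak Poincaré inequality under positive Ricci curvature [CLW2].

The closest work is Aida's paper [A4]. It proves $e_2^\lambda>0$ and $e_2^\lambda/\lambda\to\sigma_1$ for a class of rotationally symmetric manifolds, when $y$ is the pole. It also proves a version with Dirichlet conditions on a ball in which $d(\cdot,y)^2$ is sufficiently convex. Dirichlet eigenvalues on domains in pinned path groups are treated in [A5]. It is pointed out in [A4] that no compact simply connected manifold was known to give a gap, and we are not aware of a later example. For spheres, X.-M. Li [L, §2.3] conjectured that there is none.

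Our results are as follows.

- The gap exists for all $\lambda$ over compact simply connected manifolds under a conjugate point condition (Theorem 3.1). This disproves the conjecture just mentioned.
- Under positive Ricci curvature the logarithmic Sobolev inequality holds, with neither potential nor weight (Theorem 3.2).
- The limit formula of [A4] extends to arbitrary end points and to manifolds without symmetry, compact or not (Theorem 3.3). In general $\sigma_1$ must be replaced by a number which involves all geodesics from $x$ to $y$.
- The convexity hypothesis in the Dirichlet problem of [A4] is unnecessary (Theorem 3.4).
- The logarithmic Sobolev inequality over hyperbolic space, left open in [A4], is false (Theorem 3.5).

The idea is to study the measure $F^2\nu$ through its Föllmer drift [Fö, Le]. One integration by parts shows that this drift is nearly parallel. A second one brings in the index form, and yields a stochastic version of Myers's argument: long geodesics are too unstable to carry functions of small Dirichlet energy. Near the minimal geodesic we follow [A3, A4] in combining a local Clark–Ocone–Haussmann formula with IMS localization, but we need no rough path analysis.

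Section 2 explains the mechanism in $\mathbb R^N$, and Section 3 states the results. Section 4 contains the estimates on the drift, and Section 5 the analysis near geodesics. The theorems are proved in Sections 6–9.

## 2. The mechanism in $\mathbb R^N$

This section is only motivation. For $\nu=Z_\lambda^{-1}e^{-\lambda E}dx$, a unit vector $h$ and $F\in C_c^\infty(\mathbb R^N)$, integration by parts gives
$$0\le\|\partial_hF-\lambda F\partial_hE\|_{L^2(\nu)}^2=\|\partial_hF\|_{L^2(\nu)}^2+\lambda\int F^2\,\partial_h^2E\,d\nu .$$
Let $F$ be concentrated near a critical point $c$, and sum over the negative eigendirections of the Hessian. We find that $\lambda^{-1}\int|\nabla F|^2d\nu$ is at least about $\Theta(c)\|F\|^2$, where $\Theta(c)$ is the sum of the absolute values of the negative eigenvalues. Thus $\sigma_1$ competes with the numbers $\Theta(c)$, as in the harmonic approximation [S].

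On a loop space, summing over the directions $h=\phi e_i$ produces $\int\phi^2\,\mathrm{Ric}(\dot c,\dot c)dt$. Under positive Ricci curvature this is comparable with the energy of $c$, and hence with $\lambda^{-1}$ times the entropy of a measure concentrated near $c$. This suggests a logarithmic Sobolev inequality. Brownian paths have no velocity, and the Föllmer drift will serve as a substitute for $\dot c$.

## 3. Preliminaries and statement of results

Let $M$ be a connected complete Riemannian manifold of dimension $n\ge2$. We always assume the following.

**Assumption A.** The curvature tensor $R$ and $\nabla R$ are bounded.

Let $p_s$ be the kernel of $e^{s\Delta/2}$, and put $\hbar=1/\lambda$. Let $\nu=\nu^\lambda_{x,y}$ be the law on $P_{x,y}(M)$ of the bridge defined by $p_{\hbar t}$, $0\le t\le 1$. We write $\mathbb E$ for its expectation and $\|F\|$ for the norm in $L^2(\nu)$. Let $U_t$ be the horizontal lift of $\gamma$ and $b_t=\int_0^tU_s^{-1}\circ d\gamma_s$. A tensor at $\gamma_t$ is always read in the frame $U_t$, as in $R_t$ and $\mathrm{Ric}_t$.

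Let $H_0$ be the space of $h\in H^1([0,1],\mathbb R^n)$ with $h_0=h_1=0$, normed by $\|h\|^2=\int|h'|^2$. For $F=f(\gamma_{t_1},\dots,\gamma_{t_m})$ put
$$DF=\sum_i\Gamma(t_i,\cdot)\,U_{t_i}^{-1}\nabla_if\in H_0,\qquad\Gamma(s,t)=s\wedge t-st,$$
and $D_hF=\langle DF,h\rangle$. The form $\mathcal E(F)=\mathbb E\|DF\|^2$ is closable by (P3) below, and we take its closure. Its gap is $e_2^\lambda=\inf\mathcal E(F)/\mathrm{Var}(F)$. We write $\mathrm{Ent}(F^2)=\mathbb E[F^2\log(F^2/\|F\|^2)]$.

For a geodesic $c:[0,1]\to M$, the Hessian of $E$ is the index form, written in a parallel frame:
$$I_c(h)=\int_0^1\big(|h'|^2-\langle R(h,\dot c)\dot c,h\rangle\big)dt,\qquad h\in H_0 .$$
The sum of the absolute values of its negative eigenvalues is
$$\Theta(c)=\sup\Big\{-\sum_jI_c(h_j)\ :\ (h_j)\text{ a finite orthonormal family in }H_0\Big\}.$$
Fix a minimal geodesic $c_0$ from $x$ to $y$ and define
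$$\sigma_1=\inf_{\|h\|=1}I_{c_0}(h),\qquad\sigma_*=\min\Big(\sigma_1,\ \inf_{c\ne c_0}\Theta(c)\Big),$$
where $c$ runs over the geodesics from $x$ to $y$, and $\inf\emptyset=\infty$. Also put
$$\Theta_\infty(y)=\lim_{L\to\infty}\inf\{\Theta(c): c(1)=y,\ \mathrm{length}(c)\ge L\}.$$

The ratio $I_c(h)/\|h\|^2$ is invariant under affine reparametrization. Hence $\Theta$ is superadditive over disjoint subsegments. It is also lower semicontinuous, and it is positive when $c$ has an interior conjugate point. By compactness of the unit tangent sphere, $\Theta_\infty(y)>0$ if every geodesic issuing from $y$ has a point conjugate to $y$. If $M$ is compact and this holds for every $y$, then $\Theta_\infty=\infty$.

**Theorem 3.1.** *Let $M$ be compact and simply connected. Suppose that every geodesic issuing from $y$ has a point conjugate to $y$. Then $e_2^\lambda>0$ for all $x\in M$ and all $\lambda>0$.*

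Eberle's example [E1] shows that the conjugate point hypothesis cannot be dropped. The next condition is of Bakry–Émery type. The function $f$ is auxiliary and does not change the measure.

**Assumption B.** There are $f\in C^\infty(M)$ and $\kappa>0$ such that $\mathrm{Ric}+\nabla^2f\ge\kappa$ and $|\nabla^if|\le C(1+d(\cdot,y))$ for $i=1,2,3$.

**Theorem 3.2.** *Let $M$ be compact and simply connected and satisfy Assumption B, for instance $\mathrm{Ric}>0$. For all $x,y,\lambda$ there is $C$ such that $\mathrm{Ent}(F^2)\le C\,\mathcal E(F)$ for all $F$ in the domain of $\mathcal E$.*

**Theorem 3.3.** *Let $x,y\in M$ be arbitrary.*

1. *We have $\limsup_{\lambda\to\infty}e_2^\lambda/\lambda\le\sigma_*$.*
2. *If $M$ is compact, then $\liminf_{\lambda\to\infty}e_2^\lambda/\lambda\ge\min(\sigma_*,\Theta_\infty(y))$.*
3. *If Assumption B holds, or if $M$ is compact and every geodesic ray has a conjugate point, then*
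$$\lim_{\lambda\to\infty}\frac{e_2^\lambda}{\lambda}=\sigma_* .$$

Put $\rho(\gamma)=\max_td(\gamma_t,y)$. As in [A4], let $e^\lambda_{Dir,2}$ be the second min–max value of $\mathcal E$ restricted to functions vanishing outside $\{\rho<l\}$.

**Theorem 3.4.** *If $d(x,y)<l$ and $l$ is less than the injectivity radius at $y$, then $e^\lambda_{Dir,2}/\lambda\to\sigma_1$.*

This is [A4, Theorem 3.2] without the condition $\nabla^2k>1/2$. Here and below, $k=d(\cdot,y)^2/2$. Assumption A is no restriction in this theorem, since the metric may be changed outside a neighbourhood of the ball [A4, §3].

**Theorem 3.5.** *Let $M$ be hyperbolic space. For every $x,y,\lambda$ we have $\sup_F\mathrm{Ent}(F^2)/\mathcal E(F)=\infty$.*

**Examples.** (a) On the unit sphere $S^n$ with $d=d(x,y)$, we have $\sigma_1=1-d^2/\pi^2$. Every other geodesic has length at least $2\pi-d$, so $\Theta(c)\ge(2\pi-d)^2/\pi^2-1\ge\sigma_1$. Hence $e_2^\lambda/\lambda\to1-d^2/\pi^2$.

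(b) The manifolds of [A4, Theorem 3.6] have metric $dr^2+r^2e^{2\varphi(r)}g_{S^{n-1}}$, with $\varphi',\dots,\varphi^{(4)}$ bounded and $\inf r\varphi'>-1/2$. The warped product formulas give Assumption A. Since $\nabla^2(r^2/2)=I+r\varphi'P^\perp$, where $P^\perp$ is the projection orthogonal to $\partial_r$, Assumption B holds with $f$ a large multiple of $r^2$. If $y$ is the pole, there is only one geodesic, and we recover the limit $\sigma_1$.

The case of other end points is asked for in [A4, Remark 3.7], and there the limit can differ from $\sigma_1$. Take $n=2$ and a smoothed flat cone of angle slightly less than $2\pi$. Two opposite points far from the tip are joined by two minimal geodesics in the flat region. Then $\sigma_1=1$ and $\sigma_*=0$.

(c) Let $M$ be simply connected, with Assumption A and sectional curvature at most $-\beta^2<0$. Put $P=\nabla^2k$, $X=\nabla k$ and $r=|X|$. Then $|P|\le C(1+r)$, and $P\ge\max(1,\beta r)$ on $X^\perp$. Differentiate the Riccati equation $\nabla_XP+P^2-P+R(\cdot,X)X=0$. The purely radial component of $\nabla P$ vanishes, so we get $\partial_r|\nabla P|\le-\beta|\nabla P|+Cr$ for $r\ge1$. Thus Assumption B holds with $f$ a multiple of $k$, and $e_2^\lambda/\lambda\to1$.

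**Remark.** Two cases remain open. For non-compact $M$ we obtain a gap only for large $\lambda$, when $\sigma_*>0$; we do not recover the positivity for small $\lambda$ proved in [A4] for its class. For compact $M$ with $\Theta_\infty(y)<\sigma_*$ we have only the bounds (1) and (2).

We now collect the standard facts that we use. Fix $\lambda_0>0$ and let $\lambda\ge\lambda_0$. Constants may depend on $M$, on $\lambda_0$ and on a compact set containing the end points, but not on $\lambda$ or $F$ unless we say so. Let $\mathcal B$ be the set of bounded functions in the domain of $\mathcal E$. We say that $F$ *lives on* $\Sigma$ if it vanishes a.s. outside $\Sigma$.

**(P1) Heat kernel.** For $s\le1/\lambda_0$ and all $z$,
$$|\nabla_z\log p_s(z,y)|\le C\big(d(z,y)/s+s^{-1/2}\big).$$
This follows from Hamilton's gradient estimate [K] and the Li–Yau bounds [LY]. On compact subsets of $\{(z,y):z\notin\mathrm{Cut}(y)\}$, the function $\log p_s(z,y)+d(z,y)^2/2s+\frac n2\log s$ and its first two $z$-derivatives are bounded, and the function converges uniformly as $s\to0$ [NS].

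**(P2) The bridge** [H1]. We have
$$db=V\,dt+dw,\qquad V_t=\hbar\,U_t^{-1}\nabla\log p_{\hbar(1-t)}(\gamma_t,y).$$
Here $w$ is a Brownian motion of variance $\hbar$ generating the filtration $(\mathcal F_t)$, and $\int_0^1|V|dt$ has all moments. The reversed path $\check\gamma_t=\gamma_{1-t}$ has law $\nu^\lambda_{y,x}$. Reversal respects parallel transport and Stratonovich integrals, and preserves $\mathcal E$.

Suppose that $\lambda\to\infty$ and that the end points converge to a pair outside the cut locus. Then $\gamma$ and its parallel transport converge uniformly in probability to those of the minimal geodesic. Indeed, on $[0,2/3]$ the drift converges near that geodesic to $-\nabla k/(1-t)$ by (P1), and the rest follows by reversal.

**(P3) Integration by parts** [D, CM, H1, H2]. For adapted $h\in H_0$ with bounded $h'$,
$$\mathbb E[D_hF]=\mathbb E[F\,D^*h],\qquad D^*h=\lambda\int_0^1\big\langle h'+\tfrac\hbar2\mathrm{Ric}\,h,\,db\big\rangle .$$
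Let $h\in C_c^\infty((0,1),\mathbb R^n)$ be deterministic. Let $\Phi$ be either $\int\langle h',db\rangle$ or a smooth compactly supported function of finitely many $U_{t_i}$. Then
$$\mathbb E[\Phi D_hF+FD_h\Phi]=\mathbb E[F\Phi\,D^*h],$$
where $D_h\Phi$ is computed from
$$D_h\gamma_t=U_th_t,\quad\nabla_hU_t=U_tq_t,\quad D_hb_t=h_t-\int_0^tq\circ db,\quad q_t=\int_0^tR_s(\circ db_s,h_s).$$
If $h=0$ on $[T,1]$ and $F$ is $\mathcal F_T$-measurable, these are the formulas on the unpinned space, applied to $F\,p_{\hbar(1-T)}(\gamma_T,y)$. The general case follows by approximation.

**(P4) Localization.** For a fixed path $c$ and an interval $J$, the function $\max_{t\in J}d(\gamma_t,c(t))$ is in the domain, and its squared gradient is at most $\max_Jt(1-t)$; compare [A2, Lemma 2.2]. Fix a smooth $\eta:[0,\infty)\to[0,\pi/2]$ equal to $0$ on $[0,1]$ and to $\pi/2$ on $[2,\infty)$.

Let $\alpha_j\in\mathcal B$, $j\ge j_0$, take values in $[0,\pi/2]$, with only finitely many non-zero on each path. Put $\chi_j=\cos\alpha_j\prod_{j_0\le i<j}\sin\alpha_i$. Then $\sum\chi_j^2=1$ and $\sum\|D\chi_j\|^2\le\sum\|D\alpha_j\|^2$. The IMS formula [S] gives
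$$\mathcal E(F)\ge\sum_j\mathcal E(F\chi_j)-\mathbb E\Big[F^2\sum_j\|D\alpha_j\|^2\Big].$$

**(P5) Conditioning.** Given the path outside $(s,t)$, the rescaled piece on $[s,t]$ has law $\nu^{\lambda/(t-s)}_{\gamma_s,\gamma_t}$. Almost every section of $F\in\mathcal B$ belongs to the domain of the corresponding form $\mathcal E'$, and $(t-s)\,\mathbb E[\mathcal E'(F)]\le\mathcal E(F)$. This is immediate for cylindrical $F$ and extends by Fubini's theorem.

**(P6) Defective inequalities.** A conservative irreducible symmetric Dirichlet form satisfying $\|F\|^2\le C_1\mathcal E(F)+C_2\|F\|_{L^1}^2$ has a spectral gap. This is [W, Corollary 1.2], which builds on Miclo [Mi].

We also note that a bound $\mathrm{Ent}(F^2)\le C(\mathcal E(F)+\|F\|^2)$ implies
$$\|F\|^2\le r\,\mathcal E(F)+C_r\|F\|_{L^1}^2\qquad\text{for every }r>0.\tag{3.1}$$
Indeed, if $\|F\|=1$, Jensen's inequality gives $\|F\|_{L^1}^2\ge\exp(-\mathrm{Ent}(F^2))$.

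## 4. The drift of the measure $F^2\nu$

Let $F\in\mathcal B$ with $\|F\|=1$, and put
$$Q=F^2\nu,\qquad\mathsf e=\hbar\,\mathcal E(F),\qquad\mathsf h=\hbar\,\mathrm{Ent}(F^2).$$
We write $\|\cdot\|_Q$ for the norm of $L^2(Q\otimes dt)$. By Föllmer's theorem [Fö, Le], there is an adapted process $u$ such that $\tilde w=w-\int u\,dt$ is a $Q$-Brownian motion of variance $\hbar$, and $\mathsf h=\frac12\|u\|_Q^2$. Thus
$$db=v\,dt+d\tilde w,\qquad v=V+u .$$
Put $a(s,t)=\mathbb E_Q\int_s^t|v|^2$ and $a(t)=a(0,t)$. These are finite for $t<1$. The same objects for the reversed path are denoted by $\check v$, $\check a$ and so on. Reversal does not change $\mathsf e$ or $\mathsf h$.

**Lemma 4.1.** *Let $T<1$.*

1. *$\mathbb E_Q\max_{t\le T}d(\gamma_t,x)^2\le CT(1+a(T))$.*
2. *$a(T)\le C_T(1+\mathsf h)$ and $\mathbb E_Q\int_0^T|u|^2\le C_T(1+a(T))$.*
3. *If $h\in H_0$ is adapted, vanishes on $[T,1]$, and $\|h'\|_Q<\infty$, then*
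$$\Big|\mathbb E_Q\int\langle h'+\tfrac\hbar2\mathrm{Ric}\,h,v\rangle dt\Big|\le2\sqrt{\hbar\mathsf e}\,\|h'\|_Q .$$
4. *If $s\le t<t'<1$, then $a(s)\le C\big(1+\frac s{t'-t}\big)\mathsf e+C\frac s{t'-t}\,a(t,t')$.*

*Proof.* (1) Let $r=d(\gamma_t,x)$. Itô's formula for the distance and the Laplacian comparison theorem give
$$d(r^2)\le2r|v|\,dt+C\hbar(1+r)\,dt+2r\,d\beta,$$
with $\beta$ a real Brownian motion of variance $\hbar$. Apply the Burkholder and Young inequalities.

(2) By (P1), $|V_t|\le C_T(1+d(\gamma_t,x))$ for $t\le T$. Use (1), together with Gronwall's lemma for the first bound.

(3) For bounded $h'$, apply (P3) to $F^2$ and use the Schwarz inequality. In general, truncate $h'$ and let the resulting path return linearly to zero just after time $T$. The derivatives converge in $\|\cdot\|_Q$.

(4) Solve $h'+\frac\hbar2\mathrm{Ric}\,h=v1_{[0,s]}$ on $[0,t]$, and let $h$ return linearly to zero on $[t,t']$. Then $|h|\le C\int_0^s|v|$. Put $\epsilon=s/(t'-t)$. Part (3) gives
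$$a(s)\le C\sqrt{\mathsf e(1+\epsilon)a(s)}+C\sqrt{\epsilon\,a(s)\,a(t,t')}.\qquad\square$$

For deterministic $h\in C_c^\infty((t_0,T),\mathbb R^n)$ put
$$G_h=\int\langle h',db\rangle,\qquad Y_h=D_hF-\tfrac14F\int\langle\mathrm{Ric}\,h,db\rangle,$$
$$J_h=\|h\|^2-\int_0^1\Big\langle h'_t,\Big(\int_0^tR_s(v_s,h_s)ds\Big)v_t\Big\rangle dt .$$
If $\gamma$ is replaced by a geodesic $c$ and $v$ by its constant velocity, integration by parts gives $J_h=I_c(h)$.

**Lemma 4.2.** *For every $\mathcal F_{t_0}$-measurable $\Psi$ with values in $[0,1]$,*
$$-\mathbb E_Q[\Psi J_h]\le\hbar\,\mathbb E[\Psi Y_h^2]+C_h\sqrt{\hbar(1+a(T))}.\tag{4.1}$$
*Moreover,*
$$\mathbb E_Q[G_h^2]\le C_h\hbar\,(1+\mathsf e+a(T)).\tag{4.2}$$

*Proof.* Apply (P3) to $\Psi F^2$ and $\Phi=G_h$. For cylindrical $\Psi$ we have $D_h\Psi=0$, and the resulting identity extends to all $\Psi$. It reads
$$\mathbb E_Q[\Psi D_hG_h]=\mathbb E\big[\Psi\big(\lambda(FG_h)^2-2FG_hY_h\big)\big].\tag{4.3}$$
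Now $D_hG_h=\|h\|^2-\int\langle h',q\circ db\rangle$. Insert $db=v\,dt+d\tilde w$. The Itô corrections are $O(\hbar)$ by Assumption A. Also, $q_t-\int_0^tR(v,h)ds$ is $O(\sqrt\hbar)$ in $L^2(Q)$. Hence
$$\mathbb E_Q|D_hG_h-J_h|\le C_h\sqrt{\hbar(1+a(T))}.$$
Inequality (4.1) follows from $\lambda X^2-2XY\ge-\hbar Y^2$. For (4.2), take $\Psi=1$ and use $\lambda X^2-2XY\ge\frac\lambda2X^2-2\hbar Y^2$. Both $\mathbb E_Q|J_h|$ and $\hbar\mathbb E[Y_h^2]$ are at most $C_h(1+\mathsf e+a(T))$. $\square$

Next we give a dual form of the local Clark–Ocone–Haussmann formula of [A3]. Put
$$K_t=\hbar\,\big(\nabla^2\log p_{\hbar(1-t)}(\cdot,y)\big)_t-\tfrac\hbar2\mathrm{Ric}_t .$$
Given a constant $C_0$, call a time $t$ *regular* if $|(1-t)K_t+I|\le\frac14+C_0(1-t)$. Let $\hat K_t=K_t$ at regular times and $\hat K_t=-I/(1-t)$ otherwise. Define $S:H_0\to L^2([0,1],\mathbb R^n)$ by $Sh=h'-\hat Kh$.

**Lemma 4.3.** *The operator $S$ is invertible, and $\|S\|,\|S^{-1}\|\le C$, with $C$ depending only on $C_0$. Let $F\in\mathcal B$ live on the set of paths for which all $t\in[t_1,1)$ are regular.*

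1. *If $\|F\|=1$, then $\mathbb E_Q\int_{t_1}^1|u|^2\le C\hbar\mathsf e$.*
2. *If $t_1=0$ and $F=\mathbb EF+\sqrt\lambda\int\langle\alpha,dw\rangle$, then*
$$\mathrm{Var}(F)^2\le\hbar\,\mathcal E(F)\;\mathbb E\Big[\|S^{-1}\|^2\int|\alpha|^2\Big].$$
*In particular $\mathrm{Var}(F)\le C\hbar\,\mathcal E(F)$.*

*Proof.* Hardy's inequality bounds $S$. If $h'=\hat Kh+\alpha$ and $h_0=0$, then $|h|'\le(C_0-\frac3{4(1-t)})|h|+|\alpha|$. So
$$\frac{|h_t|}{1-t}\le e^{C_0}(1-t)^{-1/4}\int_0^t(1-s)^{-3/4}|\alpha_s|\,ds .$$
By the weighted Hardy inequality, the $L^2$ norm of the right side is at most $4e^{C_0}\|\alpha\|_{L^2}$. This bounds $S^{-1}$, and $S^{-1}$ preserves adaptedness.

The heat equation gives $dV=\frac\hbar2\mathrm{Ric}\,V\,dt+\hbar\nabla^2\log p_{\hbar(1-t)}\,dw$. Let $h$ be adapted, with bounded derivative, and vanish on $[0,t_1]$ and near $1$. Itô's formula for $\langle h,V\rangle$ gives $D^*h=\lambda\int\langle h'-Kh,dw\rangle$. On $\{F\ne0\}$ we may replace $K$ by $\hat K$, by locality of the Itô integral. Thus $\mathbb E[D_hF]=\lambda\mathbb E[F\int\langle Sh,dw\rangle]$. By density,
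$$\mathbb E[D_{S^{-1}\alpha}F]=\lambda\,\mathbb E\Big[F\int\langle\alpha,dw\rangle\Big]\tag{4.4}$$
for all adapted $\alpha\in L^2(\nu\otimes dt)$ vanishing on $[0,t_1]$.

Part (2) follows by the Schwarz inequality, since $\mathrm{Var}(F)=\mathbb E\int|\alpha|^2$. For (1), apply (4.4) to $F^2$ and $\alpha=u1_{\{t\ge t_1,\,|u|\le m\}}$. This gives $\lambda\|\alpha\|_Q^2\le C\sqrt{\mathcal E(F)}\|\alpha\|_Q$. Let $m\to\infty$. $\square$

By (P1) and $\nabla^2k=I+O(d(\cdot,y)^2)$, there are $\delta>0$ and $C_0$ such that $t$ is regular whenever $d(\gamma_t,y)\le2\delta$. We fix this $\delta$, and put
$$\rho_j(\gamma)=\max_{t\ge1-2^{-j}}d(\gamma_t,y).$$

**Lemma 4.4.** *If $j\ge1$ and $F$ lives on $\{\rho_j\le2\delta\}$, then $\mathsf h\le C_j(1+\mathsf e)$.*

*Proof.* Let $t_1=1-2^{-j}$ and $t_2=1-2^{-j-1}$. Lemma 4.3(1) bounds $\mathbb E_Q\int_{t_1}^1|u|^2$. Since $V$ is bounded on $[t_1,t_2]$ under $Q$, we get $a(t_1,t_2)\le C_j(1+\mathsf e)$. Lemma 4.1(4) gives the same bound for $a(t_1)$, and Lemma 4.1(2) gives it for $\mathbb E_Q\int_0^{t_1}|u|^2$. $\square$

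## 5. Analysis near geodesics

**Proposition 5.1.** *Let $\lambda_i\to\infty$ and $x_i\to x$. Let $F_i\in\mathcal B$ be normalized for $\nu^{\lambda_i}_{x_i,y}$ and live on a closed set $\Sigma\subset C([0,1],M)$. Suppose that $\mathsf e+\mathsf h$ stays bounded. Then $\Sigma$ contains a geodesic from $x$ to $y$, and*
$$\liminf_i\mathsf e\ge\inf\{\Theta(c):c\in\Sigma\text{ a geodesic from }x\text{ to }y\}.$$

*Proof.* We pass to subsequences freely, and assume that $\mathsf e$ and the initial frames converge. By Lemma 4.1(2), $a(T)$ and $\check a(T)$ are bounded for each $T<1$. Put $\xi_s=b_s/s$ and $\xi=\xi_{1/2}$.

*Step 1: $\xi_s-\xi_t\to0$ in $L^2(Q)$ for $0<s,t\le T<1$.* A component of $\xi_s-\xi_t$ equals $\int\langle g,db\rangle$, where $g$ is a step function on $[0,T]$ of mean zero. Approximate $g$ in $L^2$ by $h'$, with $h\in C_c^\infty((0,T))$. The second moment of the error is at most $2\|g-h'\|_{L^2}^2(a(T)+\hbar)$. Now apply (4.2).

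*Step 2: the drift becomes constant.* Let $0<s<T<T'<1$. Take a smooth $\phi\ge0$ equal to $1$ on $[0,T]$ and to $0$ on $[T',1]$. Put $Z_t=0$ for $t\le s$, and for $t\ge s$ put
$$Z_t=\int_s^t(v-\xi_s)dr=t(\xi_t-\xi_s)-(\tilde w_t-\tilde w_s).$$
By Step 1, $Z\to0$ in $L^2(Q\otimes dt)$ on $[0,T']$. The process $h=\phi Z$ is adapted, and $\int\langle h',\xi_s\rangle dt=0$. Hence
$$\int_s^1\phi|v-\xi_s|^2dt=\int\langle h',v\rangle dt-\int\phi'\langle Z,v-\xi_s\rangle dt .$$
By Lemma 4.1(3), the $Q$-expectation of the right side tends to zero. Therefore
$$\mathbb E_Q\int_s^T|v-\xi|^2dt\to0,\qquad\mathbb E_Q\int_0^T|v-\xi|\,dt\to0.\tag{5.1}$$
For the second limit we used $\mathbb E_Q\int_0^s|v-\xi|dt\le C\sqrt s$.

*Step 3: the paths become geodesics.* We may assume that the law of $\xi$ converges to a probability measure $\pi$. Let $c_\zeta$ be the geodesic from $x$ with initial velocity $\zeta$. The frame $U$ is the development of $\int v\,dt+\tilde w$. By (5.1) and Gronwall's lemma, its uniform distance on $[0,T]$ from the lift of $c_\xi$ tends to zero in probability.

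Lemma 4.1(1) for the reversed path gives $\mathbb E_Q\max_{t\ge T}d(\gamma_t,y)^2\le C(1-T)$ for $T\ge1/2$. So $Q$ converges weakly to the law of $c_\zeta$ under $\pi$. For $\pi$-almost every $\zeta$, the geodesic $c_\zeta$ ends at $y$ and belongs to $\Sigma$.

*Step 4: the lower bound.* We may assume that the infimum in the statement is positive. Let $\theta>0$ be smaller than it, and let $\epsilon>0$. Each $\zeta$ in the support of $\pi$ has a neighbourhood on which $-\sum_jI_{c_\zeta}(h_j)>\theta$ for one finite orthonormal family $(h_j)$ in $C_c^\infty((0,1))$. So there are finitely many $\Psi_m\in C_c(\mathbb R^n)$ and orthonormal families $(h_{mj})_j$ such that
$$\Psi_m\ge0,\qquad\sum_m\Psi_m\le1,\qquad\int\sum_m\Psi_m\,d\pi>1-\epsilon,$$
and $-\sum_jI_{c_\zeta}(h_{mj})>\theta$ on the support of $\Psi_m$.

Choose $t_0>0$ to the left of the supports of all $h_{mj}$. Apply (4.1) with $\Psi=\Psi_m(\xi_{t_0})$ and $h=h_{mj}$, and sum. We have $\hbar\mathbb E[\Psi Y_h^2]=\hbar\mathbb E[\Psi(D_hF)^2]+o(1)$. So by Bessel's inequality the right sides add up to at most $\mathsf e+o(1)$. By (5.1) and Step 3, the left sides add up, in the limit, to
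$$-\sum_{m,j}\int\Psi_m(\zeta)I_{c_\zeta}(h_{mj})\,\pi(d\zeta)\ge\theta(1-\epsilon).\qquad\square$$

Rescaling turns this semiclassical statement into one valid for every $\lambda$. For $l<\infty$, define $\Theta^l_\infty$ like $\Theta_\infty(y)$, but using only geodesics in the closed ball of radius $l$ about $y$. If $M$ is compact and $l=\operatorname{diam}M$, this is $\Theta_\infty(y)$. If $l$ is less than the injectivity radius at $y$, these geodesics have length at most $l$, so $\Theta^l_\infty=\infty$.

**Proposition 5.2.** *Let $0<\theta<\Theta_\infty^l$. For all sufficiently large $j_0$ the following holds, with $\chi=\cos\eta(\rho_{j_0}/\delta)$. If $\lambda\ge\lambda_0$ and $F\in\mathcal B$ lives on $\{\rho\le l\}$, then*
$$\hbar\mathcal E(F)\ge\hbar\mathcal E(F\chi)+\theta\big(\|F\|^2-\|F\chi\|^2\big)-C2^{-j_0}\hbar\|F\|^2,$$
*where $C$ does not depend on $j_0$.*

*Proof.* Put $\Sigma_j=\{\rho\le l,\ \rho_j\le2\delta,\ \rho_{j-1}\ge\delta\}$. A geodesic in $\Sigma_m$ that ends at $y$ has length at least $2^{m-1}\delta$. Fix $m$ so large that the infimum of $\Theta$ over these geodesics exceeds $\theta$. Consider the inequality
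$$\hbar\mathcal E(F)\ge\theta\|F\|^2.\tag{5.2}$$
There is $\lambda_1$ such that (5.2) holds for all $\lambda\ge\lambda_1$, all starting points in the ball, and all $F\in\mathcal B$ living on $\Sigma_m$. Otherwise we would find a normalized sequence with $\mathsf e<\theta$. Lemma 4.4 would bound $\mathsf h$, contradicting Proposition 5.1.

Now let $F$ live on $\Sigma_j$, where $j\ge m$ and $2^{j-m}\lambda_0\ge\lambda_1$. Condition on the path up to time $1-2^{m-j}$. The rescaled last piece is a bridge with parameter $2^{j-m}\lambda\ge\lambda_1$, and the sections of $F$ live on $\Sigma_m$. By (P5), (5.2) holds for $F$, for every $\lambda\ge\lambda_0$.

Finally apply (P4) with $\alpha_j=\eta(\rho_j/\delta)$. We have $\|D\alpha_j\|^2\le C2^{-j}$ and $\chi_{j_0}=\chi$. For $j>j_0$ the function $F\chi_j$ lives on $\Sigma_j$. $\square$

It remains to treat the minimal geodesic. Put $\rho_*(\gamma)=\max_td(\gamma_t,c_0(t))$. The following is a variant of the local estimate in [A4, §5].

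**Proposition 5.3.** *Let $y\notin\mathrm{Cut}(x)$. There is $\delta_*>0$ with the following property. If $F=F_\lambda\in\mathcal B$ live on $\{\rho_*\le2\delta_*\}$, and $\|F\|$ and $\hbar\mathcal E(F)$ stay bounded as $\lambda\to\infty$, then*
$$\sigma_1\mathrm{Var}(F)\le\hbar\mathcal E(F)+o(1).$$

*Proof.* For small $\delta_*$, the tube around $c_0$ avoids $\mathrm{Cut}(y)$. In the tube, $(1-t)K_t=-(\nabla^2k)_t+O(\hbar(1-t))$ by (P1), and $|\nabla^2k-I|\le C(\delta_*+1-t)^2$. So all times are regular, for small $\delta_*$ and suitable $C_0$.

Let $K^0_t=-\nabla^2k(c_0(t))/(1-t)$, read in the parallel frame along $c_0$, and let $S_0h=h'-K^0h$. The matrix $K^0$ is symmetric and satisfies $(K^0)'+(K^0)^2+R(\cdot,\dot c_0)\dot c_0=0$. Hence $\|S_0h\|^2=I_{c_0}(h)$, as in [A4, Lemma 4.1]. The operator $S_0$ is invertible by the argument of Lemma 4.3, so $\|S_0^{-1}\|^2=1/\sigma_1$. By (P2), $\sup_t(1-t)|\hat K_t-K_t^0|\to0$ in $\nu$-probability. Hardy's inequality then shows that $\|S^{-1}\|^2\to1/\sigma_1$, boundedly and in probability.

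By Lemma 4.3(1), $\mathrm{Ent}(F^2)\le C\hbar\mathcal E(F)$, so the functions $F^2$ are uniformly integrable. Truncation at a high level does not increase $\mathcal E$ and changes the variance uniformly little. We may therefore assume that the $F$ are uniformly bounded. By Burkholder's inequality, $\int|\alpha|^2$ in Lemma 4.3(2) is then bounded in $L^2(\nu)$. That lemma gives
$$\mathrm{Var}(F)^2\le\hbar\mathcal E(F)\big(\sigma_1^{-1}\mathrm{Var}(F)+o(1)\big),$$
which proves the claim. $\square$

## 6. Proof of Theorem 3.1

For based loops the next lemma is due to Aida [A1]. We include a proof for arbitrary end points, using a subdivision of time as in [E2].

**Lemma 6.1.** *If $M$ is compact and simply connected, then $\mathcal E$ is irreducible.*

*Proof.* By the chain rule it suffices to show that an indicator function $g\in\mathcal B$ with $Dg=0$ is constant. Here $\lambda$ is fixed. Let $N=2^m$, $z_i=\gamma_{i/N}$ and $g_N(z)=\mathbb E[g\mid z_1,\dots,z_{N-1}]$. By compactness, $\delta$ and $C_0$ can be chosen independently of the end points.

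There is $\delta'>0$ such that a bridge with parameter $N\lambda$, whose end points are at distance less than $\delta'$, satisfies $\rho\le\delta$ except with probability $Ce^{-cN}$. This follows by comparing each half of the bridge with Brownian motion, using the Gaussian bounds on $p$. Let $O_N$ be the open set of $z$ with $d(z_{i-1},z_i)<\delta'$ for all $i$.

Condition on $z\in O_N$, and regard $g$ as a function of one of the $N$ independent pieces. By (P5), its gradient vanishes. Apply Lemma 4.3(2) to its product with the cut-off $\cos\eta(\rho/\delta)$ of that piece. We find that its variance is at most $Ce^{-cN}$. By the Efron–Stein inequality,
$$g_N(1-g_N)\le CNe^{-cN}\quad\text{a.e. on }O_N .$$
So, for large $N$, $g_N$ omits the interval $(\frac14,\frac34)$ on $O_N$.

Next we show $g_N\in W^{1,2}(M^{N-1})$. Let $Z$ be a smooth vector field on $M^{N-1}$ having only an $i$-th component. Take $\phi\in C_c^\infty((\frac{i-1}N,\frac{i+1}N))$ with $\phi(i/N)=1$. Apply (P3) with $F=g$, $h=\phi e_j$ and $\Phi_j=\langle U_{i/N}e_j,Z(z)\rangle$. We have
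$$\sum_jD_{\phi e_j}\Phi_j=\operatorname{div}Z+\langle Z,\Xi\rangle,$$
where $\Xi\in L^2(\nu)$ comes from the terms $q_{i/N}$. Hence $|\mathbb E[g\operatorname{div}Z]|\le C_N\|Z\|_{L^2}$. The density of $z$ is smooth and positive, so the assertion follows.

A Sobolev function which omits an interval stays on one side of it on each connected open set. So on each component of $O_N$, either $g_N\le\frac14$ a.e. or $g_N\ge\frac34$ a.e. Any two paths are homotopic. By uniform continuity of the homotopy, their points $z$ lie in the same component of $O_N$ for all large $N$. Since $g_N\to g$ a.s., the function $g$ is constant. $\square$

*Proof of Theorem 3.1.* Take $\lambda_0=\lambda$ and $0<\theta<\Theta_\infty(y)$. Apply Proposition 5.2 with $l=\operatorname{diam}M$ and $j_0$ so large that $C2^{-j_0}\hbar\le\theta/2$. We get
$$\tfrac\theta2\|F\|^2\le\hbar\mathcal E(F)+\theta\|F\chi\|^2-\hbar\mathcal E(F\chi).$$
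By Lemma 4.4 and (3.1), the last two terms together are at most $C\|F\|_{L^1}^2$, with $C$ depending on $\lambda$. The resulting inequality extends from $\mathcal B$ to the whole domain by truncation. Lemma 6.1 and (P6) finish the proof. $\square$

## 7. Entropy estimates and proof of Theorem 3.2

We keep the notation of Section 4, and put $\mathsf a=a(\frac12)+\check a(\frac12)$. The first lemma controls the entropy by the two halves of the path, each seen from its own end. It begins with a logarithmic Sobolev inequality with potential, of the kind found in [Gr, GM].

**Lemma 7.1.** *We have $\mathsf h\le C(1+\mathsf e+\mathsf a)$.*

*Proof.* Put
$$\beta_t=\int_0^t\big(I-\tfrac\hbar2(1-s)\mathrm{Ric}_s\big)db_s,\qquad W_s=\frac{\beta_1-\beta_s}{1-s}-V_s .$$
Let $\bar u=u1_{\{t\le T,\,|u|\le m\}}$ and $h_t=(1-t)\int_0^t\bar u_s(1-s)^{-1}ds$. Then $h'$ is bounded and $\|h\|^2=\int|\bar u|^2$. Integration by parts in time gives
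$$\hbar D^*h=\int\langle\bar u,db\rangle-\int\Big\langle\bar u_s,\frac{\beta_1-\beta_s}{1-s}\Big\rangle ds .$$
Applying (P3) to $F^2$, we obtain
$$\|\bar u\|_Q^2=\hbar\mathbb E[D_h(F^2)]+\mathbb E_Q\int\langle\bar u,W\rangle ds .$$
Use the Schwarz inequality, and let $m\to\infty$ and $T\to1$. This gives $\|u\|_Q\le2\sqrt{\hbar\mathsf e}+\|W\|_Q$. It remains to show that $\|W\|_Q^2\le C(1+\mathsf a)$.

For $s\le\frac12$,
$$|W_s|\le2|\beta_{1/2}-\beta_s|+2|\beta_1-\beta_{1/2}|+C(1+d(\gamma_s,x)).$$
Each term has second moment at most $C(1+\mathsf a)$. For the middle one, pass to the Stratonovich integral and reverse time.

For $s\ge\frac12$, put $r=1-s$ and work in the frames of the reversed path. Let $\tilde k\in C_c^\infty(M)$ equal $k$ near $y$. Let $g=d^4/(1+d^2)$, where $d=d(\cdot,y)$, and put $g_r=g(\check\gamma_r)$. By (P1),
$$|\hbar\nabla\log p_{\hbar r}(\cdot,y)+\nabla\tilde k/r|\le C(1+\sqrt g/r).$$
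By Itô's formula, $\nabla\tilde k(\check\gamma_r)=\int_0^r\nabla^2\tilde k\,d\check b+O(r)$. Reversing the integral $\beta_1-\beta_s$, we therefore get
$$|W_{1-r}|\le\frac1r\Big|\int_0^rB_t\,d\check b_t\Big|+C\Big(1+\frac{\sqrt{g_r}}r\Big),\qquad B_t=(\nabla^2\tilde k)_t-I+\tfrac\hbar2t\,\mathrm{Ric}_t .$$
Here $|B_t|\le C\min(1,\sqrt{g_t}+t)$. Split $d\check b$ into its drift and martingale parts. Use Hardy's inequality for the first and the Itô isometry for the second. This gives
$$\mathbb E_Q\int_{1/2}^1|W|^2ds\le C\Big(1+\check a(\tfrac12)+\int_0^{1/2}\frac{\mathbb E_Qg_r}{r^2}dr\Big).$$

Finally, $|\nabla g|\le C\sqrt g$, and $\Delta g\le C\sqrt g$ by Laplacian comparison. With $\omega_t^2=\mathbb E_Q(1+|\check v_t|)^2$, Itô's formula for the distance gives
$$\mathbb E_Qg_r\le C\int_0^r(\mathbb E_Qg_t)^{1/2}\omega_t\,dt,\qquad\text{hence}\qquad(\mathbb E_Qg_r)^{1/2}\le C\int_0^r\omega_t\,dt .$$
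By Hardy's inequality, $\int_0^{1/2}r^{-2}\mathbb E_Qg_r\,dr\le C(1+\check a(\frac12))$. $\square$

The next lemma is the stochastic form of Myers's argument.

**Lemma 7.2.** *For $T<1$, $\phi\in C_c^\infty((0,T))$ and $\epsilon>0$,*
$$\mathbb E_Q\int\phi^2\,\mathrm{Ric}(v,v)\,dt\le\epsilon\,a(T)+C_{\phi,\epsilon}(1+\mathsf e).$$

*Proof.* Suppose first that $\phi$ is supported in an interval of length $\ell$. Put $Z_t=\int_0^t\phi\,\mathrm{Ric}\,v\,ds$ and $A=\mathbb E_Q\int\phi^2|v|^2dt$. Since $\sum_i\langle e_i,R(v,e_i)v'\rangle=-\mathrm{Ric}(v,v')$, we have
$$\sum_{i=1}^nJ_{\phi e_i}=n\int\phi'^2+\int\phi'\langle Z,v\rangle=n\int\phi'^2+\int\langle(\phi Z)',v\rangle-\int\phi^2\mathrm{Ric}(v,v).$$
Below, $C$ does not depend on $\phi$. We have $\hbar\mathbb E[Y_{\phi e_i}^2]\le C_\phi(1+\mathsf e)+C\ell A$. So (4.1) gives
$$-\sum_i\mathbb E_QJ_{\phi e_i}\le C\ell A+C_\phi\big(1+\mathsf e+\sqrt{a(T)}\big).$$
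Apply Lemma 4.1(3) to $h=\phi Z$. Its Ricci term is at most $C\,\mathbb E_Q(\int|\phi v|)^2\le C\ell A$, so
$$\mathbb E_Q\int\langle(\phi Z)',v\rangle\le C\ell A+C_\phi\sqrt{\mathsf e\,a(T)} .$$
Combining the three displays,
$$\mathbb E_Q\int\phi^2\mathrm{Ric}(v,v)\le C\ell A+C_\phi\Big(1+\mathsf e+\sqrt{(1+\mathsf e)a(T)}\Big).$$
In general, write $\phi^2$ as a finite sum of squares of smooth functions with supports of length at most $\ell$, where $C\ell\|\phi\|_\infty^2\le\epsilon/2$. Add the inequalities and use Young's inequality. $\square$

**Proposition 7.3.** *Suppose that Assumption B holds, and that $F$ lives on $\{\rho\le l\}$. Let $\Lambda\ge1$ bound $|\nabla^if|$, $i=1,2,3$, on the closed ball of radius $l$ about $y$. Then*
$$\mathsf a+\mathsf h\le C(1+\hbar\Lambda^2)(1+\mathsf e),$$
*with $C$ independent of $l$.*

*Proof.* Let $\tau\le\frac18$ and $T=1-\tau$. Choose $\phi\in C_c^\infty((\tau,T))$ equal to $1$ on $[2\tau,1-2\tau]$, such that $\psi=\phi^2$ satisfies $|\psi''|\le C\tau^{-2}$.

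Put $Z_t=(\nabla f)_0+\int_0^t(\nabla^2f)\,v\,ds$. By Itô's formula, $Z_t-(\nabla f)_t$ has $L^2(Q)$ norm at most $C\Lambda\sqrt\hbar$. We have
$$\int\psi\,\nabla^2f(v,v)=\int\langle(\psi Z)',v\rangle-\int\psi'\langle Z,v\rangle .$$
Estimate the first term by Lemma 4.1(3), noting that $\|\psi Z\|_Q\le C\Lambda$ and $\|(\psi Z)'\|_Q\le C_\tau\Lambda\sqrt{1+a(T)}$. In the second term, replace $Z$ by $\nabla f$ and use
$$\frac d{dt}\mathbb E_Qf(\gamma_t)=\mathbb E_Q\big[\langle\nabla f,v\rangle+\tfrac\hbar2\Delta f\big].$$
This gives
$$\mathbb E_Q\int\psi\,\nabla^2f(v,v)\le\int\psi''\,\mathbb E_Qf(\gamma_t)\,dt+C_\tau\Lambda\sqrt{\hbar(1+\mathsf e)(1+a(T))}.$$
Add Lemma 7.2, use Assumption B, and put $X=(1+\hbar\Lambda^2)(1+\mathsf e)$. For every $\epsilon>0$ we obtain
$$\kappa\,a(\tfrac12,\tfrac34)\le\epsilon\,a(T)+C_{\tau,\epsilon}X+\int\psi''\,\mathbb E_Qf(\gamma_t)\,dt.\tag{7.1}$$

By Lemmas 4.1(2) and 7.1, $a(T)\le C_\tau(1+\mathsf e+\mathsf a)$. Since $|f|\le C(1+d(\cdot,y)^2)$, Lemma 4.1(1) bounds the last term in (7.1) by $C_\tau+C(a(2\tau)+\check a(2\tau))$. By Lemma 4.1(4),
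$$a(2\tau)\le C\mathsf e+C\tau\,a(\tfrac14,\tfrac12),\qquad a(\tfrac12)\le C\mathsf e+C\,a(\tfrac12,\tfrac34),$$
and likewise for $\check a$. Hence (7.1) and its reversed version give
$$\mathsf a\le C_{\tau,\epsilon}X+(C\tau+C_\tau\epsilon)\,\mathsf a .$$
Choose $\tau$, and then $\epsilon$, so that the last coefficient is at most $\frac12$. Then $\mathsf a\le CX$, and Lemma 7.1 bounds $\mathsf h$. $\square$

*Proof of Theorem 3.2.* For compact $M$, Proposition 7.3 applies to every normalized $F\in\mathcal B$ with a fixed $\Lambda$. So
$$\mathrm{Ent}(F^2)\le C\mathcal E(F)+C\lambda\|F\|^2\qquad(\lambda\ge\lambda_0).$$
This extends to the whole domain by truncation. By (3.1), Lemma 6.1 and (P6), there is a spectral gap. Rothaus's inequality
$$\mathrm{Ent}(F^2)\le\mathrm{Ent}((F-\mathbb EF)^2)+2\,\mathrm{Var}(F)$$
then removes the term $\|F\|^2$. $\square$

## 8. Proof of Theorems 3.3 and 3.4

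**Upper bound.** Let $c$ be a geodesic from $x$ to $y$, let $N$ be large, and put $t_i=i/N$. Describe points $z_i$ near $c(t_i)$, $0<i<N$, by normal coordinates $\xi_i$ in the parallel frame along $c$. The function
$$E_N(\xi)=\tfrac N2\sum_{i=1}^Nd(z_{i-1},z_i)^2-E(c),\qquad z_0=x,\ z_N=y,$$
vanishes to second order at $0$. Its Hessian is $B(\xi,\xi)=I_c(\mathcal J_\xi)$, where $\mathcal J_\xi$ is the broken Jacobi field with values $\xi_i$ at the times $t_i$.

Let $P_\xi\in H_0$ be the piecewise linear interpolation of the $\xi_i$. Give $\mathbb R^{n(N-1)}$ the Euclidean norm $\|P_\xi\|$. The dual norm has matrix $\Gamma(t_i,t_j)$. Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of $B$ for this norm.

For $\psi\in C_c^\infty(\mathbb R^{n(N-1)})$, define a cylindrical function of $z_i=\gamma_{t_i}$ by
$$F_\psi=\psi(\sqrt\lambda\,\xi)\,e^{\lambda E_N(\xi)/2}.$$
On its support, the density of $\xi$ is $C_\lambda e^{-\lambda E_N}(1+o(1))$, by (P1). Conditionally on $\xi$, the frames $U_{t_i}$ converge to those along $c$, by (P2) and (P5). After a normalization independent of $\psi$, we get
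$$\|F_\psi\|^2\to\int\psi^2d\xi,\qquad\hbar\mathcal E(F_\psi)\to\int|\nabla\psi+\tfrac12\psi B\xi|^2d\xi .$$

The limiting form is a sum of one dimensional oscillators. The $j$-th has spectrum $\{\mu_j^-+m|\mu_j|:m=0,1,\dots\}$, where $\mu^-=\max(-\mu,0)$; if $\mu_j=0$, its spectrum is $[0,\infty)$. So the bottom of the spectrum is $\sum\mu_j^-$. For $c=c_0$ the bottom is $0$, and the second min–max value is $\mu_1$.

Now $e_2^\lambda$ is at most the maximum of $\mathcal E(F)/\|F\|^2$ on any two dimensional space. Take either two functions at $c_0$, or one at $c_0$ and one at $c\ne c_0$. In the second case the supports are disjoint for large $\lambda$. Hence
$$\limsup e_2^\lambda/\lambda\le\min\Big(\mu_1(c_0),\ \sum_j\mu_j^-(c)\Big).$$

It remains to let $N\to\infty$. The field $h=P_\xi-\mathcal J_\xi$ vanishes at the $t_i$, so it is $I_c$-orthogonal to $\mathcal J_\xi$. For large $N$,
$$\tfrac12\|h\|^2\le I_c(h)=-\int\langle R(P_\xi,\dot c)\dot c,h\rangle dt\le CN^{-1}\|P_\xi\|_{L^2}\|h\| .$$
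Therefore $0\le I_c(P_\xi)-B(\xi,\xi)\le CN^{-2}\|P_\xi\|_{L^2}^2$. By density of piecewise linear paths, $\limsup_N\mu_1(c_0)\le\sigma_1$. Also $\sum\|h_j\|_{L^2}^2\le n/6$ for any orthonormal family in $H_0$, so $\sum\mu_j^-(c)\le\Theta(c)+CN^{-2}$. This proves Theorem 3.3(1).

For Theorem 3.4, multiply the functions at $c_0$ by a fixed smooth function of $\rho$ which equals $1$ near $d(x,y)$ and vanishes for $\rho\ge l$. Its gradient is bounded, and it equals $1$ with conditional probability tending to one. So the limits above are unchanged.

**Lower bound.** We treat three cases together: $M$ compact, Assumption B, and the Dirichlet problem. The claimed bounds are $\min(\sigma_*,\Theta_\infty(y))$, $\sigma_*$ and $\sigma_1$ respectively. We may assume that the claimed bound is positive, and we let $\theta>0$ be smaller than it.

Then $y\notin\mathrm{Cut}(x)$. In the Dirichlet case this is assumed. In the other cases, a conjugate end point would give $\sigma_1=0$, and a second minimal geodesic would have $\Theta=0$.

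Let $F=F_\lambda\in\mathcal B$ satisfy $\|F\|=1$ and $\mathbb EF\to0$, with $\mathsf e$ bounded along a sequence $\lambda\to\infty$. In the Dirichlet case, let $F$ live on $\{\rho\le l\}$. It suffices to show that $\liminf\mathsf e\ge\theta$.

*Step 1: removing the far part.* We find a cut-off $\chi$, independent of $\lambda$ and equal to $1$ near $c_0$, such that
$$\hbar\mathcal E(F)\ge\hbar\mathcal E(F\chi)+\theta(1-\|F\chi\|^2)-o(1),\tag{8.1}$$
and such that $\mathsf h\le C(1+\mathsf e)$ for all normalized functions living on $\{\chi\ne0\}$. In the compact and Dirichlet cases, Proposition 5.2 and Lemma 4.4 provide $\chi$.

Under Assumption B, apply (P4) with $\alpha_j=\eta(2^{-j}\rho)$, and put $\chi=\chi_{j_0}$. Proposition 7.3 gives the entropy bound. For $j>j_0$, the function $F\chi_j$ lives on $\{l/4\le\rho\le l\}$ with $l=2^{j+1}$, and we may take $\Lambda=Cl$. For the normalization of $F\chi_j$, Lemma 4.1(1) and Proposition 7.3 give
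$$l^2/16\le\mathbb E_Q\rho^2\le C(1+\mathsf a)\le C(1+\hbar l^2)(1+\mathsf e).$$
So its value of $\mathsf e$ is at least $c\min(l^2,\lambda)-1$. This exceeds $\theta$ when $j_0$ and $\lambda$ are large, which proves (8.1).

*Step 2: splitting at $c_0$.* Put $\alpha=\eta(\rho_*/\delta_*)$, $F_0=F\chi\cos\alpha$ and $F_1=F\chi\sin\alpha$. By (P4),
$$\hbar\mathcal E(F\chi)\ge\hbar\mathcal E(F_0)+\hbar\mathcal E(F_1)-o(1).$$
The function $F_1$ lives on the closed set $\{\rho_*\ge\delta_*\}$, which does not contain $c_0$. In the Dirichlet case it also lives on $\{\rho\le l\}$, which contains no other geodesic from $x$ to $y$. By the entropy bound and Proposition 5.1, $\hbar\mathcal E(F_1)\ge\theta\|F_1\|^2$ for large $\lambda$.

By (P2), $\nu(\chi\cos\alpha\ne1)\to0$, so $\mathbb EF_0\to0$. Proposition 5.3 gives $\hbar\mathcal E(F_0)\ge\theta\|F_0\|^2-o(1)$. Inserting these bounds in (8.1), we get $\hbar\mathcal E(F)\ge\theta-o(1)$.

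This proves the three lower bounds. The remaining case of Theorem 3.3(3) follows from (2), since there $\Theta_\infty=\infty$. $\square$

## 9. Proof of Theorem 3.5

We use paths which go far out, run quickly round a small loop with holonomy $\pi$, and come back. In the parallel frame, the two long legs then pull in opposite directions and cancel.

By scaling, let the curvature be $-1$. In a totally geodesic plane, fix a quadrilateral of area $\pi$, with vertices $o_0,\dots,o_3$ and $o_4=o_0$. Fix a unit vector $\omega$ at $o_0$ tangent to that plane. By the Gauss–Bonnet formula, parallel transport round the quadrilateral sends $\omega$ to $-\omega$.

Let $L$ be large. After an isometry we may assume that $x=\exp_{o_0}(L\omega)$, with $y$ at the given distance from $x$. As $L\to\infty$, the unit vectors at a point $z$ towards $x$ and towards $y$ converge, locally uniformly, to one smooth vector field $\omega(z)$, with $\omega(o_0)=\omega$.

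Let $t_j=\frac12+j/L$ and $z_j=\gamma_{t_j}$ for $0\le j\le4$. Let $\varrho$ be the density of $z=(z_0,\dots,z_4)$. Choose a smooth $\varphi$, independent of $L$, supported in $\prod_jB_\epsilon(o_j)$ and with $\int\varphi^2=1$. Put $F=\varphi/\sqrt\varrho$, so that $\|F\|=1$. By Jensen's inequality and the Gaussian bound on the heat kernel,
$$\mathrm{Ent}(F^2)\ge-\log\nu(F\ne0)\ge-\log\nu\big(d(\gamma_{1/2},x)\ge L-1\big)\ge cL^2\tag{9.1}$$
for large $L$, with $c>0$ independent of $\epsilon<1$.

Since $\|\Gamma(t_j,\cdot)-\Gamma(\frac12,\cdot)\|^2\le4/L$, we have
$$\|DF\|^2\le C\Big|\sum_jU_{t_j}^{-1}\nabla_jF\Big|^2+\frac CL\sum_j|\nabla_jF|^2,\qquad\sqrt\varrho\,\nabla_jF=\nabla_j\varphi-\tfrac12\varphi\,\nabla_j\log\varrho .$$
On hyperbolic space, $|s\nabla_z\log p_s(z,z')-\exp_z^{-1}z'|\le Cs$ for all $z,z'$ and bounded $s$ [A4, Lemma 3.9(2)]. Hence, uniformly on the support of $\varphi$,
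$$\frac{\nabla_j\log\varrho}{\lambda L}\to g_j(z)=\exp_{z_j}^{-1}z_{j-1}+\exp_{z_j}^{-1}z_{j+1}.$$
For $j=0$ the first term is to be read as $2\omega(z_0)$, and for $j=4$ the second term as $2\omega(z_4)$.

Given $z$, the four short pieces are bridges with parameter $\lambda L$. By (P2), the parallel transport from $z_0$ to $z_j$ converges to the transport $\tau_j$ along the broken geodesic. The terms belonging to each side cancel in pairs, so
$$\sum_j\tau_j^{-1}g_j(z)=2\omega(z_0)+2\tau_4^{-1}\omega(z_4)=O(\epsilon).$$
It follows that $\limsup_{L\to\infty}L^{-2}\mathcal E(F)\le C\lambda^2\epsilon^2$. Since $\epsilon$ is arbitrary, (9.1) proves the theorem. $\square$
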